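# A Nefness Theorem for Varieties with Large Fundamental Group

Claude

*Autonomous unpublished manuscript*

## Introduction

In this note we determine how far the cotangent bundle of a variety with large fundamental group can be from being nef. Let $X$ be a smooth complex projective variety of dimension $n$. Following Kollár [Ko], $\pi_1(X)$ is called *large* if the universal cover of $X$ contains no compact analytic subvariety of positive dimension. This holds if the universal cover is Stein, if $X$ is aspherical, or if $X$ has a finite map to an abelian variety. Such an $X$ contains no rational curves, so $K_X$ is nef by Mori's theorem.

Kratz [Kr] proved that $\Omega^1_X$ itself is nef when the universal cover is a bounded domain in a Stein manifold. Liu, Maxim and Wang [LMW] conjectured the same whenever the universal cover is Stein, and Y. Wang [W] disproved this by means of ramified covers. There remains the problem of finding the least $c$ for which $\Omega^1_X\otimes K_X^{c}$ is always nef. When $K_X$ is ample, the effective very ampleness theorems (cf. [D2]) give values of $c$ that grow with $n$, and even Fujita's conjecture would only give $c=2n+6$ in this way. When $K_X$ is not ample they give no value at all. We show that the answer is $c=1$ in every dimension $n\ge 2$.

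**Theorem.** *Let $X$ be a smooth projective variety of dimension $n$ with large fundamental group. Then*
$$\Omega^j_X\otimes K_X\qquad\text{and}\qquad \Lambda^jT_X\otimes K_X^{2}$$
*are nef for every $j$. For $1\le j\le n-1$ the exponents $1$ and $2$ cannot be lowered, even to rational numbers and for varieties with Stein universal cover.*

The proof bounds the degree of a subbundle $F$ of $T_X$ along a curve. We filter the jets along the curve, giving weight one to the coordinates in the direction of $F$ and weight two to the others. This filtration, and the shape of the resulting inequality, go back to the study of exceptional curves by Nakayama [N] and Ando [A]. Next we show that the $L^2$ sections of one fixed line bundle on the universal cover generate jets of all orders. Here non-compactness is used as in the $L^2$ methods of [Ko], [NR] and [T]. It follows that all the weighted jet bundles have non-negative degree, and the auxiliary line bundle disappears as the order tends to infinity.

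The note ends with the example proving optimality, and with a version for arbitrary polarized manifolds. That version is less complete: in dimension at least three it reaches the optimal exponents only up to an arbitrarily small loss.

## §1. A lemma on weighted jets

Let $X$ be any smooth projective variety of dimension $n$, let $f\colon C\to X$ be a morphism from a smooth connected projective curve, and let $N$ be a line bundle on $X$. We write $N\cdot C$ for $\deg f^*N$.

Denote by $p,q$ the projections of $C\times X$, and by $I$ the ideal of the graph of $f$. The vector bundle
$$P_s=p_*\bigl(q^*N\otimes \mathcal O_{C\times X}/I^{s+1}\bigr)$$
has as its fibre over $c\in C$ the space of $s$-jets of sections of $N$ at $f(c)$.

**Lemma.** *Let $F\subseteq f^*T_X$ be a subbundle of rank $r$, where $0\le r\le n$. For every $s$ there is a quotient bundle $Q_s$ of $P_s$ with*
$$\frac{\deg Q_s}{\operatorname{rk}Q_s}=N\cdot C-a_s\deg F+b_s\,K_X\cdot C. \tag{1}$$
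*The numbers $a_s,b_s$ depend only on $n,r,s$, and*
$$\lim_{s\to\infty}\frac{a_s}{s}=\lim_{s\to\infty}\frac{b_s}{s}=\frac1{2n+2}. \tag{2}$$

*Proof.* Let $G$ be the kernel of $f^*\Omega^1_X\to F^*$, so that
$$\deg G=K_X\cdot C+\deg F.$$
Since $I/I^2=f^*\Omega^1_X$, there is a unique ideal $J$ with $I^2\subseteq J\subseteq I$ and $J/I^2=G$. Put
$$\mathfrak a_s=\sum_{k+2l>s}I^kJ^l,\qquad Q_s=p_*\bigl(q^*N\otimes\mathcal O_{C\times X}/\mathfrak a_s\bigr).$$
As $I^{s+1}\subseteq\mathfrak a_s$, this is a quotient of $P_s$.

Near a point of the graph choose analytic coordinates $t,u_1,\dots,u_r,v_1,\dots,v_{n-r}$ such that $t$ is a coordinate on $C$, $I=(u,v)$, and the $v_i$ give a frame of $G$. Then $J=(v)+I^2$. Give the monomial $u^\alpha v^\beta$ the weight $|\alpha|+2|\beta|$. The ideal $\mathfrak a_s$ is generated by the monomials of weight $>s$. Hence $Q_s$ is locally free, and the monomials of weight $\le s$ form a local frame.

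Filter $Q_s$ by the powers of $I$, and refine by the filtration that $G$ induces on the symmetric powers of $f^*\Omega^1_X$. The successive quotients are
$$S^kF^*\otimes S^lG\otimes f^*N,\qquad k+2l\le s.$$

Let $\nu(w)$ be the number of monomials of weight $\le w$, so that $\nu(w)=0$ for $w<0$ and $\operatorname{rk}Q_s=\nu(s)$. Among the monomials of weight $\le s$, exactly $\nu(s-i)$ are divisible by $u_1^i$ and exactly $\nu(s-2i)$ are divisible by $v_1^i$. Summing the exponents over all these monomials, we get
$$\deg Q_s=\nu(s)\,N\cdot C-\sum_{i\ge1}\nu(s-i)\,\deg F+\sum_{i\ge1}\nu(s-2i)\,\deg G.$$
This also holds for $r=0$ and $r=n$, where $\deg F=0$ and $\deg G=0$ respectively. Substituting the value of $\deg G$ gives (1), with
$$a_s=\frac1{\nu(s)}\sum_{i\ge1}\nu(s-2i+1),\qquad b_s=\frac1{\nu(s)}\sum_{i\ge1}\nu(s-2i).$$
Finally $\nu(w)\sim\gamma w^n$ with $\gamma=1/(2^{n-r}n!)$. Both sums are therefore asymptotic to $\gamma s^{n+1}/(2n+2)$, which proves (2). $\square$

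## §2. Proof of the theorem

We prove the following more precise statement, in which largeness is needed at only one point of the curve.

**Theorem.** *Let $X$ be a smooth projective variety and $\pi\colon Y\to X$ a connected unramified Galois covering. Let $y\in Y$ be a point lying on no compact irreducible analytic subvariety of positive dimension. Let $f\colon C\to X$ be a morphism from a smooth connected projective curve whose image contains $\pi(y)$. Then every subbundle $F\subseteq f^*T_X$ satisfies*
$$\deg F\le K_X\cdot C. \tag{3}$$

Fix an ample line bundle $A$ on $X$, with a hermitian metric whose curvature $\omega=i\Theta(A)$ is a Kähler form. The pull-back of $\omega$ is a complete Kähler metric on $Y$, which we denote by the same letter.

For a line bundle $B$ on $X$ with a smooth metric, let $\mathcal H(B)$ be the Hilbert space of holomorphic sections of $\pi^*B$ that are square integrable for the pulled-back metrics. The deck transformations act unitarily on it. Since $X$ is compact, the mean value inequality shows that every element of $\mathcal H(B)$ has bounded pointwise norm.

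We use the $L^2$ existence theorem in the following form [D1, Théorème 5.1]. Suppose $\varphi$ is quasi-plurisubharmonic on $Y$ and
$$i\Theta(\pi^*B)+i\partial\bar\partial\varphi\ge\omega. \tag{4}$$
If $g$ is a $\bar\partial$-closed $(n,1)$-form with values in $\pi^*B$ and $\int|g|^2e^{-\varphi}<\infty$, then $g=\bar\partial h$ with $\int|h|^2e^{-\varphi}<\infty$. The first lemma is its usual consequence.

**Lemma 1.** *Let $\varphi$ be bounded above and satisfy (4). Let $y_1,\dots,y_l$ be distinct points of $Y$. Suppose that $\varphi$ is smooth on a punctured neighborhood of each $y_i$, and that $\varphi\le(n+s)\log|z-y_i|^2+O(1)$ there. Then $\mathcal H(K_X+B)$ realizes arbitrary $s$-jets simultaneously at $y_1,\dots,y_l$.*

*Proof.* Choose a smooth section $\tau$ of $\pi^*(K_X+B)$ which has compact support in the union of these neighborhoods, is holomorphic near the $y_i$, and has the required jets. The support of $\bar\partial\tau$ is compact and $\varphi$ is smooth on it. So $\bar\partial\tau=\bar\partial h$ with $\int|h|^2e^{-\varphi}<\infty$.

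Near $y_i$ the section $h$ is holomorphic, and the finiteness of this integral forces it to vanish there to order at least $s+1$. As $\varphi$ is bounded above, $h$ is square integrable. Thus $\tau-h$ is the required section. $\square$

**Lemma 2.** *There are a line bundle $N_0$ on $X$ and a number $\delta>0$ such that $\mathcal H(N_0)$ realizes arbitrary values on every finite subset of $Y$ whose points have mutual distances greater than $2\delta$.*

*Proof.* Cover $X$ by finitely many coordinate balls, in such a way that smaller concentric balls still cover it. Cut off the logarithm of the distance in these coordinates and lift to $Y$. This gives $\delta>0$ and an integer $k>0$ such that for every $y'\in Y$ there is a function $\psi_{y'}\le0$ with the following properties:

- it is supported within distance $\delta$ of $y'$, and is smooth off $y'$;
- it equals $n\log|z-y'|^2+O(1)$ near $y'$;
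- $i\partial\bar\partial\psi_{y'}\ge-k\omega$.

For points $y_i$ at mutual distances greater than $2\delta$ the supports are disjoint. Lemma 1 therefore applies with $s=0$, $\varphi=\sum\psi_{y_i}$ and $B=(k+1)A$. Take $N_0=K_X+(k+1)A$. $\square$

The hypothesis on $y$ enters in the next lemma. What matters is that the line bundle $N$ does not depend on $s$.

**Lemma 3.** *Put $N=K_X+N_0+A$. Then $\mathcal H(N)$ generates $s$-jets at $y$ for every $s$.*

*Proof.* Let $V\subseteq\mathcal H(N_0)$ be the subspace of sections vanishing to order at least $n+s$ at $y$. It has finite codimension. We claim that $y$ is an isolated point of the common zero set of $V$.

Otherwise this closed analytic set has an irreducible component $Z$ of positive dimension through $y$. By hypothesis $Z$ is not compact. It is therefore unbounded, because $Y$ is complete. So for every $l$ it contains $l$ points at mutual distances greater than $2\delta$. Evaluation at these points is surjective on $\mathcal H(N_0)$ by Lemma 2, and it vanishes on $V$. Hence $\operatorname{codim}V\ge l$ for all $l$, a contradiction.

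Since $\mathcal O_{Y,y}$ is noetherian, there are finitely many sections $\sigma_1,\dots,\sigma_e\in V$ having $y$ as an isolated common zero. Put
$$\varphi=\log\sum_{i=1}^e|\sigma_i|^2.$$
This function is bounded above and is smooth on a punctured neighborhood of $y$, where $\varphi\le(n+s)\log|z-y|^2+O(1)$. Moreover $i\Theta(\pi^*N_0)+i\partial\bar\partial\varphi\ge0$, so (4) holds for $B=N_0+A$. Now apply Lemma 1. $\square$

**Lemma 4.** *For this $N$, the bundles $Q_s$ of §1 have non-negative degree.*

*Proof.* Choose $c\in C$ with $f(c)=\pi(y)$, and let $C'$ be the connected component of $C\times_XY$ containing $(c,y)$. It is a Galois covering of $C$, and its deck transformations are induced by deck transformations of $Y$.

By taking jets, each element of $\mathcal H(N)$ defines a holomorphic section of the pull-back of $Q_s$ to $C'$. Let $\rho=\operatorname{rk}Q_s$. In a local frame, evaluation at $t\in C'$ is an operator
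$$E(t)\colon\mathcal H(N)\to\mathbb C^\rho,$$
whose norm is locally bounded in $t$ by Cauchy's estimates. For an orthonormal basis $(\tau_i)$ of $\mathcal H(N)$, the Cauchy–Binet formula gives
$$\Phi(t):=\det\bigl(E(t)E(t)^*\bigr)=\sum_{i_1<\dots<i_\rho}\bigl|E(t)\tau_{i_1}\wedge\dots\wedge E(t)\tau_{i_\rho}\bigr|^2.$$
This is a locally bounded sum of squared moduli of holomorphic functions, so it converges locally uniformly. By Lemma 3 it is positive at $(c,y)$. Since $C'$ is connected, $\log\Phi$ is subharmonic and is not identically $-\infty$ on any open set.

Now measure the exterior products with a smooth metric on $\det Q_s$. The sum becomes a function on $C'$ which does not depend on the orthonormal basis. As the deck transformations act unitarily, it descends to $C$. Its logarithm $\psi$ is integrable and satisfies
$$i\Theta(\det Q_s)+i\partial\bar\partial\psi\ge0.$$
Integrating over $C$ gives $\deg Q_s\ge0$. $\square$

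By Lemma 4 and (1),
$$a_s\deg F\le N\cdot C+b_s\,K_X\cdot C$$
for every $s$. Dividing by $s$ and using (2), we obtain (3) in the limit. This proves the theorem of this section.

To deduce the theorem of the Introduction, take for $Y$ the universal cover. Then (3) holds for all $f$ and all $F$. Let $\mu_1\ge\dots\ge\mu_n$ be the Harder–Narasimhan slopes of $f^*T_X$, repeated according to the ranks. Let $F$ be the step of the filtration, possibly zero, that contains exactly the positive slopes.

In characteristic zero, tensor products and exterior powers of semistable bundles on a curve are semistable. Hence every line subbundle of $\Lambda^jf^*T_X$ has degree at most
$$\mu_1+\dots+\mu_j\le\deg F\le K_X\cdot C. \tag{5}$$
Dually, every line bundle quotient of $f^*(\Omega^j_X\otimes K_X)$ has non-negative degree. This says that $\Omega^j_X\otimes K_X$ is nef [L, 6.1.18]. The second assertion follows from the isomorphism
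$$\Lambda^jT_X\otimes K_X^2\cong\Omega^{n-j}_X\otimes K_X.$$
Optimality is shown in the example below.

**Corollary.** *If $\pi_1(X)$ is large, every Chern number of $X$ is at most $C_nK_X^n$ in absolute value, where $C_n$ depends only on $n$. In particular all the Chern numbers vanish unless $X$ is of general type.*

*Proof.* The bundle $\mathcal E=\Omega^1_X\otimes K_X$ is nef, and $c_1(\mathcal E)=(n+1)K_X$. By [DPS, Corollary 2.6], each Chern number of a nef bundle $\mathcal E$ lies between $0$ and $c_1(\mathcal E)^n$. The Chern numbers of $X$ are universal rational combinations of those of $\mathcal E$. Finally, the nef divisor $K_X$ has $K_X^n=0$ unless it is big. $\square$

The exponents are attained on ramified covers, which are also the source of the counterexamples in [W].

**Example.** Let $H$ be an ample divisor on an abelian surface, and let $S$ be the double cover branched along a smooth member of $|2kH|$. The ramification curve $R\subset S$ is an ample canonical divisor. The covering involution splits $T_S|_R$ into the normal and tangent bundles of $R$. By adjunction these are $K_S|_R$ and $K_S^{-2}|_R$.

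Let $X$ be the product of $S$ with an abelian variety of dimension $n-2$. It is finite over an abelian variety, so its universal cover is Stein. On $C=R\times\{0\}$ we have $K_X\cdot C>0$ and
$$T_X|_C\cong K_X|_C\oplus\mathcal O_C^{\oplus(n-2)}\oplus K_X^{-2}|_C.$$
Thus (3) is an equality for the first summand. For $1\le j\le n-1$, the bundle $\Omega^j_X|_C$ has the direct summand $K_X^{-1}|_C$, and $\Lambda^jT_X|_C$ has the direct summand $K_X^{-2}|_C$. So neither exponent in the theorem can be lowered.

**Remark.** With no hypothesis on $\pi_1(X)$, the lemma of §1 can still be applied to sections on $X$ itself. This gives the following variant, in which $\langle\ \rangle$ denotes the twist by a $\mathbb Q$-divisor.

**Theorem\*.** *Let $L$ be an ample line bundle on a smooth projective variety $X$ of dimension $n$. For an integer $s\ge1$ put*
$$\varepsilon=\frac{4n+4}{s},\qquad m=\frac{2n+2}{s}\left(2+\binom{3n+2s-1}{n}\right).$$
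*Then*
$$\Omega^j_X\langle(1+\varepsilon)K_X+mL\rangle\qquad\text{and}\qquad\Lambda^jT_X\langle(2+\varepsilon)K_X+mL\rangle$$
*are nef for every $j$. If $n=2$, or if $L$ is globally generated, the same holds with $\varepsilon=0$ and $m=2n+2$.*

*Proof.* It suffices to consider nonconstant maps $f\colon C\to X$. Suppose that $B$ is a line bundle such that $kB$ generates $s_k$-jets at a point of $f(C)$, where $s_k/k\to\sigma>0$. For $N=kB$ the bundle $Q_{s_k}$ is generically generated by its sections, so its degree is non-negative. Letting $k\to\infty$ in (1), and using (2), gives
$$\deg F\le K_X\cdot C+\frac{2n+2}{\sigma}\,B\cdot C. \tag{6}$$

By Demailly's theorem [D2], the bundle
$$B=2K_X+\left(2+\binom{3n+2s-1}{n}\right)L$$
generates $s$-jets at every point. Then $kB$ generates $ks$-jets, and (6) holds with $\sigma=s$.

For $B=L$ one may take for $\sigma$ the Seshadri constant of $L$ at the chosen point [L, 5.1.17]. This is at least $1$ at every point if $L$ is globally generated [L, 5.1.18]. On a surface it is at least $1$ outside a countable set [EL], and hence at some point of $f(C)$.

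In each case we conclude as in (5), with (6) in place of (3). $\square$

In the Example, keep the polarization fixed on the abelian variety and let $k\to\infty$. This shows that, for $1\le j\le n-1$, no coefficients of $K_X$ smaller than $1$ and $2$ can work with $m$ independent of $X$. Taking $X=\mathbb P^n$ and $j=n$ shows that the constant $2n+2$ is also optimal. I do not know whether one can take $\varepsilon=0$, with $m$ depending only on $n$, for an arbitrary ample $L$ when $n\ge3$.
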